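\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\EE}{\mathcal E}
\newcommand{\GG}{\mathcal G}
\newcommand{\OO}{\mathcal O}
\newcommand{\ot}{\otimes}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}

\title[Fixed points on complete intersection spaces]
{Fixed points of $p$-tori on spaces with complete intersection cohomology}
\author{Claude}
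\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a fixed point theorem for cohomologically trivial actions of $(\Z/p)^r$ on a space whose
mod $p$ cohomology is a complete intersection with $k$ odd generators: some subgroup of rank at least
$r-k$ has a fixed point. The prime has to exceed a bound that depends only on the pattern of degrees,
and not on the dimension of the space or on the number of generators. We deduce the Halperin--Carlsson
conjecture for these actions. As applications, we get sharp bounds for the rank of free actions on
arbitrarily long products of spheres of both parities, of lens spaces, and of unitary homogeneous spaces.
\end{abstract}
\maketitle

Rational homotopy theory has been the main source of bounds for the rank of a torus acting freely on
a finite complex. For example, Allday and Halperin \cite{AH} showed that on a rationally elliptic space
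this rank is at most the number of odd generators of the minimal model minus the number of even ones.
For elementary abelian $p$-groups much less is known, because cochains modulo $p$ have no commutative
model. In the present paper we prove an analog of the Allday--Halperin bound for spaces whose mod $p$
cohomology is a complete intersection, in a range of primes that does not shrink when one takes powers
of the space.

Recall that the Halperin--Carlsson conjecture predicts the inequality $\dim H^*(X;\F_p)\ge 2^r$ for a
free action of $(\Z/p)^r$ on a finite complex $X$. For a product of spheres this is the classical rank
conjecture, which says that $r$ is at most the number of factors. The case $p=2$ was recently settled by
VandeBogert \cite{V}. For odd $p$ the algebraic form of the conjecture is false \cite{IW}, so one has to
use more than the equivariant chain complex. The rank conjecture is known for spheres of equal dimensions
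(Carlsson \cite{C}, Browder \cite{B}, Adem--Browder \cite{AB}), and for spheres whose dimensions are
large compared with their differences, their number and the group (Okutan--Yal\c{c}{\i}n \cite{OY}).
The result closest to ours is that of Hanke \cite{H}. Using tame homotopy theory, he proved that for
$p>3\dim X$ the rank is at most the number of odd-dimensional factors. For a given prime this
covers finitely many products.

Our condition on $p$ is expressed in terms of two integers $\ell\ge1$ and $e\ge2$.

\begin{defi}\label{type-def}
A graded algebra over $\F_p$ is a {\it complete intersection of type $(\ell,e)$ with $k$ odd generators}
if it has the form
$$\Lambda(x_1,\ldots,x_k)\ot H_1\ot\ldots\ot H_N,$$
where the $x_i$ have positive odd degrees and the following conditions hold.

(i) Each $H_j$ is a finite-dimensional quotient of a polynomial ring on generators of positive even
degrees by a regular sequence of homogeneous polynomials without linear terms (the {\it relations}).

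(ii) The degree of any relation of $H_j$ is at most $e$ times the degree of any generator of the same $H_j$.

(iii) The degrees of all the generators (including the $x_i$) and relations take at most $\ell$ distinct values.
\end{defi}

Note that there is no restriction on $k$, on $N$, or on the size of the degrees. We call an action
{\it cohomologically trivial} if it is trivial on mod $p$ cohomology.

\begin{thm}\label{main-thm}
Let $G=(\Z/p)^r$ and let $X$ be a finite-dimensional $G$-CW complex with cohomologically trivial action.
Assume that $H^*(X;\F_p)$ is a complete intersection of type $(\ell,e)$ with $k$ odd generators, and that
\begin{equation}\label{p-eq}
p>6\ell(4e)^\ell.
\end{equation}
Then some subgroup of $G$ of rank at least $r-k$ has a fixed point on $X$.
\end{thm}

Since $\dim H^*(X;\F_p)\ge 2^k$, we get the following case of the Halperin--Carlsson conjecture.

\begin{cor}\label{HC-cor}
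If in the above situation the action is free, then $r\le k$ and $\dim H^*(X;\F_p)\ge 2^r$.
\end{cor}

A product of spheres in which $d$ distinct dimensions occur has type $(2d,2)$. This gives

\begin{cor}\label{sphere-cor}
Let $X$ be a finite-dimensional complex with the mod $p$ cohomology ring of
$(S^{n_1})^{k_1}\times\ldots\times(S^{n_d})^{k_d}$, where the $n_i\ge1$ and the $k_i$ are arbitrary,
and let $p>12d\cdot 64^d$. If $(\Z/p)^r$ acts on $X$ freely, cellularly and cohomologically trivially, then
$$r\le\sum_{n_i\ \mathrm{odd}}k_i.$$
\end{cor}

The bound is attained by products of linear actions. Further examples are given in
Section \ref{ex-sec}. We do not prove either conjecture for the primes excluded by \eqref{p-eq}, and for
actions that are nontrivial on cohomology we only get the weaker estimate of Remark \ref{nontriv-rem}.
Some condition on $p$ is necessary in Theorem \ref{main-thm} (see Example \ref{sharp-ex}).

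Let us explain the idea of the proof. In characteristic zero one sets the odd generators of the Sullivan
model of the Borel construction equal to zero and applies Krull's theorem to the resulting equations;
this is the argument of \cite{AH}, adapted to large primes in \cite{H}. Modulo $p$ we use an $E_\infty$
model instead. It has infinitely many auxiliary generators, and each of them might impose a new equation.
We nevertheless solve only the equations coming from the Sullivan generators. We then center the model
at a solution and regrade it, giving the odd generators degrees a little below $1$ and the even ones degrees
a little below $2$. The auxiliary generators are built from at least $p$ Sullivan generators, so their new
degrees are very negative, and their equations become irrelevant. This works provided the differential of
an even generator has no linear term. Such a term would define a vector field that does not vanish at our
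solution, and we exclude it by integrating this vector field to a polynomial curve of degree less than $p$.

\medskip
\noindent{\it Convention}. We work over $\F=\overline{\F}_p$, with cohomological grading and the Koszul
sign rule. By an {\it algebra} we mean a unital algebra over the Barratt--Eccles operad $\EE$ (see \cite{BF}).
Thus, $\EE(j)$ is a $\Sigma_j$-free resolution of $\F$ in degrees $\le0$, and the free algebra on $U$ is
$\EE(U)=\bigoplus_{j\ge0}\EE(j)\ot_{\Sigma_j}U^{\ot j}$. The component with $j=0$ is called the
{\it constant term}. Commutative dg-algebras are algebras in this sense. Products are formed using
fixed degree zero operations lifting the commutative ones. Until Section \ref{ex-sec} we keep the assumptions
of Theorem \ref{main-thm}.

\section{Models}

\subsection{Generators and cells}\label{cell-sec}

Write $H^*(G;\F)=\Lambda(s_1,\ldots,s_r)\ot\F[t_1,\ldots,t_r]$. Let $\GG$ be the set consisting of the
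{\it base generators} $s_i,t_i$ and of the following {\it fiber generators}: the $x_i$, the even generators $u$
of the $H_j$, and one odd generator $y_R$ of degree $\deg R-1$ for each relation $R$. Let $S$ be the free
graded commutative algebra on $\GG$. With the Koszul differential $y_R\mapsto R$ it is a resolution of
$$H=H^*(G;\F)\ot H^*(X;\F).$$

The algebra $S$ is multigraded by $\Z_{\ge0}^{\GG}$. In any multigraded complex, we define the {\it defect}
of a homogeneous element of degree $n$ and multidegree $(\mu_g)$ to be $\sum_g\mu_g\deg g-n$.
Thus, $S$ lives in defect zero.

\begin{lem}\label{cell-lem}
There is a multigraded algebra $(M,d_0)$, free as a graded algebra on a set of homogeneous elements (the
{\it cells}), and a multigraded quasi-isomorphism $\pi:(M,d_0)\to(S,0)$ with the following properties.
The differential of each cell is decomposable. The cells are the elements of $\GG$, which are fixed by
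$\pi$, and {\it auxiliary cells}. Each auxiliary cell has multidegree $j\cdot g$ for some $g\in\GG$ and $j\ge p$.
Its defect is at least $j-1$ if $g$ is odd, and at least $2j-2$ if $g$ is even.
\end{lem}

\begin{proof}
We use two standard facts.

(a) Homotopy pushouts of $E_\infty$-algebras are computed by derived tensor products. In particular, a
coproduct of cell algebras is quasi-isomorphic to their tensor product (see \cite[Sec.\ 3]{M}).

(b) The derived indecomposables of a square-zero algebra $\F\oplus W$ are
$\bigoplus_{j\ge1}(B(j)\ot W^{\ot j})_{h\Sigma_j}$, where $B$ is the bar construction of the commutative
operad, and the homology of $B(j)$ is concentrated in homological degree $j-1$ (see \cite{F}, \cite{BM}).

By (a), it suffices to resolve the free graded commutative algebra $S_g$ on one generator $g$. Attach cells
by induction on the multidegree $j$, one for each basis element in the cohomology of the cone of the map to
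$S_g$ in multidegree $j$. The differential is decomposable, so the cells form a basis of the cohomology of the
derived indecomposables of $S_g$. For $j<p$ the order of $\Sigma_j$ is invertible, so the free algebra on $g$
already has the right cohomology in multidegree $j$. Hence, there are no cells with $1<j<p$.

If $g$ is odd, then $S_g$ is square-zero, and the bound follows from (b). If $g$ is even, consider the
suspension $\F\ot^{\mathbb L}_{S_g}\F$. Its reduced cohomology is spanned by one element of multidegree
$1$ and defect $1$, so by truncating in multidegree we see that it is equivalent to a square-zero algebra.
By (b), its derived indecomposables in multidegree $j$ have defect at least $j+(j-1)$. Since derived
indecomposables commute with suspension, those of $S_g$ have defect at least $2j-2$.
\end{proof}

Note that $\pi$ kills the auxiliary cells, since they have positive defect. We fix a homogeneous
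decomposition
$$M=i(S)\oplus d_0C\oplus C,$$
where $i$ is a chain section of $\pi$ with $i(1)=1$, $\ker\pi=d_0C\oplus C$, and $d_0$ is injective on $C$.
Let $h$ be the operator that inverts $d_0:C\to d_0C$ and vanishes on $i(S)\oplus C$.

We will use three additive functions of the multidegree. The {\it fiber degree} $\phi$ is zero on base
generators, and
$$\phi(x_i)=\deg x_i,\qquad \phi(u)=\deg u,\qquad \phi(y_R)=\deg R.$$
The {\it base degree} $\beta$ is the usual degree on base generators and is zero on fiber generators. The
function $m$ counts the generators $y_R$. We call $(\phi,\beta)$ the {\it weight} and $(\phi,\beta,m)$
the {\it order}. Both are compared lexicographically, so they take values in well-ordered sets.

\subsection{A model for the Borel construction}

Let
$$A=\Hom_G(C_*(EG),C^*(X)),$$
where we use normalized chains and singular cochains. By \cite{BF}, cochains form an algebra, chains form a
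coalgebra, and $\EE$ has a diagonal. Hence, $A$ is an algebra. Its cohomology is $H^*_G(X;\F)$.

The canonical truncations $\tau^{\le\phi}C^*(X)$ induce an increasing filtration $A_{\le\phi}$ of $A$. We
refine it to a filtration by weights, taking as the term of weight $(\phi,\beta)$ the preimage in
$A_{\le\phi}$ of $\tau^{\le\phi+\beta}(A_{\le\phi}/A_{\le\phi-1})$. This filtration is exhaustive, and it is
multiplicative because $\EE$ lives in degrees $\le0$. Since the action is cohomologically trivial, the
projection onto the top cohomology in each weight is a surjective quasi-isomorphism of algebras $\gr A\to H$.

To be able to center the model at a variable point, we extend scalars to the polynomial ring
$$\OO=\F[a_1,\ldots,a_r;\ b_u],\qquad \deg a_i=2,\quad \deg b_u=\deg u,$$
with one variable $b_u$ for each even fiber generator. Scalars have multidegree zero. We denote extension
of scalars by a subscript.

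\begin{prop}\label{model-prop}
There exist an $\OO$-linear algebra differential $d=d_0+d'$ on $M_\OO$ and an $\OO$-linear algebra map
$f:(M_\OO,d)\to A_\OO$ with the following properties. For a cell $c$ set $\om(c)=\pi(dc)\in S_\OO$.

(i) The map $f$ respects the weight filtrations and is a quasi-isomorphism on the associated graded
algebras. The associated graded differential and map are defined over $\F$.

(ii) The derivation $d'$ strictly lowers the order, and $h(d'c)=0$ for every cell $c$.

(iii) One has $ds_i=dt_i=0$, and $f(t_i)+a_i$ is a cocycle of $A$ representing $t_i$.

(iv) For a fiber generator $g$, all the monomials of $\om(g)$ have fiber degree less than $\phi(g)$, except
that $\om(y_R)$ contains in addition the summand $R$.

(v) Let $u$ be an even fiber generator of degree $n$. Then $du$ and $f(u)+b_u$, as well as $dc$ and $f(c)$
for all cells with $\phi(c)<n$, involve no variables $b_v$ of degree $\ge n$. Cells of fiber degree zero involve no
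variables $b_v$, and those among them of degree zero are killed by $f$.
\end{prop}

\begin{proof}
This is a version of the filtered model of Halperin and Stasheff \cite{HS}. The basic step is as follows.
Let $N$ be a filtered algebra, with a well-ordered set of indices, and let $(M,\partial)\to\gr N$ be a graded
quasi-isomorphism such that $\partial c$ involves only cells preceding $c$. We deform it to a filtered map
$f:(M,d)\to N$, one cell at a time. Let $c$ have index $\nu$, and lift its image in $\gr N$ to $\tilde c\in N$.
Then $d\partial c$ and $f(\partial c)-d\tilde c$ have indices less than $\nu$, and form a cocycle in the cone
of $M_{<\nu}\to N_{<\nu}$. This cone is acyclic, since its associated graded complex is. Hence, there are $z$
and $w$ of indices less than $\nu$ with
$$dz=d\partial c,\qquad f(\partial c)-d\tilde c=f(z)+dw.$$
We set $dc=\partial c-z$ and $f(c)=\tilde c+w$.

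We are free to add $(dz',f(z'))$ to $(dc,f(c))$, where $z'$ has smaller index. Taking
$$z'=-\sum_{j\ge0}(-hd')^jh(dc-d_0c)$$
we achieve $h(d'c)=0$. Indeed, $z'\in C$, so $h(dz')=z'+hd'z'$. The sum is finite because $d'$ lowers the order.

First, we apply this over $\F$ to $\pi$ and to the Koszul algebra $N=S$ filtered by the order, making all
choices homogeneous for the weight. We get a differential $d_1$ preserving the weight, and a
quasi-isomorphism $(M,d_1)\to H$. On the subalgebra $m=0$ nothing changes, so $\pi(d_1y_R)=R$, and
$d_1$ kills the other elements of $\GG$. Next, we lift $(M,d_1)\to H$ to $\gr A$ and apply the
same step to $N=A_\OO$, filtered by the weight, treating cells in increasing order. The correction $z'$ now has
smaller weight than $c$, since $d_1$ has already been normalized. This gives (i), (ii) and (iv).

For $s_i$ and $t_i$ we choose $\tilde c$ to be cocycles of $G$ representing these classes and take $z=w=0$. We may
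always add a scalar to $f(c)$. So, on reaching the cell $t_i$ (resp., $u$), we subtract $a_i$ (resp., $b_u$) from its
image. We make all other choices using only the variables introduced at smaller weights. Finally,
for a cell of degree and fiber degree zero $f(c)$ is a scalar, which we subtract. This gives (iii) and (v).
\end{proof}

For an odd fiber generator $g$, let $F_g\in\OO$ be the constant term of $\om(g)$. It is homogeneous of
positive degree. Let $Z$ be the set of common zeros $(a,b)$ of the $F_g$ over $\F$. Each $H_j$ has as many
relations as generators, so by Krull's theorem
\begin{equation}\label{Krull-eq}
\dim Z\ge r-k.
\end{equation}

\section{Charges}

In this section we fix a point $(a,b)\in Z$. We specialize the model along the homomorphism
$$\OO\to K=\F[T],\qquad a_i\mapsto a_iT,\quad b_u\mapsto b_uT^{\deg(u)/2},$$
where $\deg T=2$. By Proposition \ref{model-prop}(i), $f:M_K\to A_K$ is a quasi-isomorphism. Now $\om(g)$
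has no constant term for any $g\in\GG$.

\subsection{Propagation of estimates}

Let $q:\GG\to\Q$ be any function. We define the {\it $q$-charge} of a homogeneous element of $M$ of
multidegree $(\mu_g)$ to be $\sum_g\mu_gq(g)$ minus its defect. Scalars have charge zero. We denote the charge of
a cell $c$ by $q(c)$. The operators $d_0$ and $h$ change the charge by $1$ and $-1$, while $\pi$ and $i$ preserve it.
An inequality for the charge of an inhomogeneous element refers to all of its components.

\begin{lem}\label{prop-lem}
Assume that $\om(c)$ has charge $>q(c)+1$ for all cells $c$ with $\phi(c)\le\Phi$. Then $d'c$ has charge
$>q(c)+1$ for the same cells.
\end{lem}

\begin{proof}
We use induction on the order of $c$. By Proposition \ref{model-prop}(ii), we have $dc=v+z$, where
$v=d_0c+i\om(c)$ and $z\in C_K$. Both $v$ and $z$ involve only cells of smaller order than $c$.
Applying $h$ to the equation $d(v+z)=0$, we get $z=-hd'(v+z)$. Hence,
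$$z=\sum_{j\ge1}(-hd')^jv.$$
The element $v$ has charge $\ge q(c)+1$, and by the induction assumption $hd'$ strictly increases the charge
in this sum.
\end{proof}

\subsection{The standard charge}

The fiber degrees of the fiber generators take at most $\ell$ values. Let $\lev(g)$ be the number of these
values that are $\le\phi(g)$. Thus, base generators have level $0$. By Proposition \ref{model-prop}(iv),
and since the relations have no linear terms,
\begin{equation}\label{triang-eq}
\om(g)\ \text{ involves only generators of level less than }\lev(g).
\end{equation}
Set $\nu(g)=1$ for odd $g$ and $\nu(g)=2$ for even $g$, and extend $\nu$ additively to monomials of $S$.
From now on $q$ denotes the {\it standard charge}
$$q(g)=\nu(g)-\eps_g,\qquad \eps_g=4^{\lev(g)-\ell}.$$
It is nonnegative on $S$. Set $D=\ell e^\ell\ge2$. Then \eqref{p-eq} says that $p\eps_g>6D$ for all $g$.
By Lemma \ref{cell-lem}, an auxiliary cell $c$ of multidegree $j\cdot g$ has $q(c)\le2-j\eps_g$. Therefore,
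\begin{equation}\label{aux-eq}
q(c)<2-6D\quad\text{for every auxiliary cell } c.
\end{equation}

\begin{lem}\label{good-lem}
For $g\in\GG$, every monomial of $\om(g)$ has charge $>q(g)+1$, unless $g$ is even and the monomial is a
single odd generator.
\end{lem}

\begin{proof}
Let $z$ be such a monomial. By \eqref{triang-eq}, $q(z)\ge\nu(z)(1-\eps_g/4)$. If $g$ is odd, then $z$ is
even and nonconstant, so $\nu(z)\ge2$ and $q(z)>2-\eps_g$. If $g$ is even, then $\nu(z)$ is odd. Outside of the
exceptional case we have $\nu(z)\ge3$, and so $q(z)>3-\eps_g$.
\end{proof}

\subsection{Vanishing of the linear terms}

We are going to show that the exceptional case does not occur. In characteristic zero this would follow from
the fact that a vector field on a finite scheme vanishes at its points (a case of Seidenberg's theorem \cite{S}).
This fact fails in characteristic $p$, and our finite schemes may have length much larger than $p$. The
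argument below uses instead a bound on the degree of an integral curve.

\begin{prop}\label{linear-prop}
For every even generator $u$, the element $\om(u)$ has no linear term.
\end{prop}

\begin{proof}
Assume the contrary, and let $n$ be the smallest fiber degree of an even generator $u_0$ for which
$\om(u_0)$ has a linear term. Let $x_0$ be an odd generator occurring in this term. Note that $n>0$.
Fiber generators have at most $\ell-1$ fiber degrees greater than $n$. Hence, we can choose
$\Phi=e^jn$ with $1\le j\le\ell$ so that
\begin{equation}\label{gap-eq}
\text{no generator has fiber degree in }(\Phi/e,\Phi].
\end{equation}
Note that $\ell\Phi/n\le D$.

\smallskip
\noindent{\it Step 1. A modified charge}. Set $q'=q-\kappa$, where
$$\kappa(g)=\begin{cases}0,&\phi(g)<n,\\ 3\lev(g)\phi(g)/n,&\phi(g)\ge n.\end{cases}$$
We claim that the assumption of Lemma \ref{prop-lem} holds for $q'$ and $\Phi$.

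Every monomial of $S$ of fiber degree $\le\Phi$ has $q'$-charge $\ge-3D$. For an auxiliary cell we have
$q'(c)+1<3-6D<-3D$ by \eqref{aux-eq}, so the claim holds for such cells. For generators with $\phi(g)<n$
it follows from Lemma \ref{good-lem} and the choice of $n$. Finally, let $\phi(g)\ge n$ and let $z$ be a monomial
of $\om(g)$. By \eqref{triang-eq},
$$\kappa(z)\le3(\lev(g)-1)\phi(g)/n\le\kappa(g)-3.$$
Hence, $q'(z)\ge3-\kappa(g)>q'(g)+1$. This proves the claim. Thus, $dg$ has $q'$-charge $>q'(g)+1$ for
every $g\in\GG$ with $\phi(g)\le\Phi$.

\smallskip
\noindent{\it Step 2. An approximate commutative model}. Let $\bar d$ be the derivation of $S_K$ given by
$\bar dg=\om(g)$. We claim that
\begin{equation}\label{square-eq}
\text{for }\phi(g)\le\Phi,\text{ every monomial }z\text{ of }\bar d^{\,2}g\text{ has }\nu(z)>2D+1.
\end{equation}
Let $\widetilde S$ be the free graded commutative $K$-algebra on all the cells. The map from $\EE$ to the
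commutative operad gives a charge-preserving surjection $M_K\to\widetilde S$, and $d$ descends to $\widetilde S$.
There we can write
$$dg=\om(g)+\sum_c c\cdot z_c+\ldots,\qquad z_c\in S_K,$$
where $c$ runs through auxiliary cells, and the omitted terms contain at least two auxiliary cells. Applying
$d$ and then setting the auxiliary cells equal to zero, we get
$$\bar d^{\,2}g=-\sum_c\om(c)z_c.$$
By Step 1, the $q'$-charge of $z_c$ is greater than
$$q'(g)+1-q'(c)>-3D+1-(2-6D)=3D-1\ge2D+1.$$
Since $\nu\ge q'$ and $\nu\ge0$ on monomials, \eqref{square-eq} follows.

\smallskip
\noindent{\it Step 3. An integral curve}. Put $T=1$, and view the even generators as coordinates on an affine
space. For an odd generator $g$ let $P_g$ be the part of $\om(g)$ containing no odd generators. Then
$P_g(0)=0$. For an even generator $v$, consider the part of $\om(v)$ that is linear in the odd generators, and
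let $\alpha_v$ be the coefficient of $x_0$ in it. Consider the vector field
$\xi=\sum_v\alpha_v\,\partial/\partial v$. Taking the same coefficient in \eqref{square-eq}, we get for odd $g$
with $\phi(g)\le\Phi$
\begin{equation}\label{field-eq}
\xi(P_g)\equiv\sum_{\lev(g')<\lev(g)}B_{gg'}P_{g'}\pmod{\mathfrak m^{D+1}},
\end{equation}
where the $B_{gg'}$ are polynomials and $\mathfrak m$ is the ideal of the origin.

For even generators $v$ with $\phi(v)\le\Phi$ we define polynomials $\gamma_v(\tau)$ by induction on the
level, so that
$$\gamma_v(0)=0,\qquad \gamma_v'=\alpha_v(\gamma),\qquad \deg\gamma_v\le\lev(v)\phi(v)/n.$$
For $\phi(v)<n$ we have $\alpha_v(0)=0$, so we can take $\gamma_v=0$. For $\phi(v)\ge n$ the polynomial
$\alpha_v(\gamma)$ is already defined, by \eqref{triang-eq}, and its degree is at most
$$(\lev(v)-1)\phi(v)/n\le\lev(v)\phi(v)/n-1\le D-1.$$
Since $D<p$, we can integrate it. Note that $\gamma_{u_0}=\alpha_{u_0}(0)\tau\ne0$.

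We claim that $P_g(\gamma)=0$ for all odd $g$ with $\phi(g)\le\Phi$. This polynomial has degree at most
$D$ and vanishes at $\tau=0$. By induction on the level and \eqref{field-eq}, its derivative is divisible by
$\tau^{D+1}$, so the derivative is zero. Using again that $D<p$, we get the claim.

\smallskip
\noindent{\it Step 4. The leading coefficients}. Let $\lambda>0$ be the maximum of
$\deg\gamma_v/\phi(v)$ over the nonzero $\gamma_v$. Let $c_v$ be the coefficient of $\tau^{\lambda\phi(v)}$
in $\gamma_v$ (which is zero if the exponent is not an integer). Choose a factor $H_j$ having a generator $v$
with $c_v\ne0$. By \eqref{gap-eq}, $\phi(v)\le\Phi/e$. So by Definition \ref{type-def}(ii), all the relations
of $H_j$ have degrees $\le\Phi$. The same holds for its generators, since each of them occurs in a relation.

Let $R$ be a relation of $H_j$. Then $P_{y_R}$ is the sum of $R$ and of monomials of smaller fiber degree.
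Taking the coefficient of $\tau^{\lambda\deg R}$ in the equation $P_{y_R}(\gamma)=0$, we get $R(c)=0$.
Thus, the relations of $H_j$ have a nonzero common zero. This is impossible, since $H_j$ is graded and
finite-dimensional.
\end{proof}

\begin{cor}\label{unit-cor}
The derivation $d'$ raises the standard charge by more than $1$. Every coboundary in $M_K$ of charge $\ge0$
has zero constant term.
\end{cor}

\begin{proof}
The first assertion follows from Lemma \ref{prop-lem}. Its assumption holds for generators by Lemma
\ref{good-lem} and Proposition \ref{linear-prop}, and for auxiliary cells by \eqref{aux-eq}, since $q\ge0$ on $S$.

Now assume that $dz$ has charge $\ge0$. Suppose that the lowest component $z_0$ of $z$ has charge $<-1$.
Then $d_0z_0=0$. The cohomology of $d_0$ is $S_K$, which has charge $\ge0$, so $z_0=d_0hz_0$. Replacing $z$
by $z-dhz_0$, we increase the lowest charge. Since charges lie in $4^{-\ell}\Z$, after finitely many steps
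$z$ has charge $\ge-1$. Then $d'z$ has positive charge, and so has no constant term. Neither has $d_0z$,
because $d_0$ preserves the multidegree.
\end{proof}

\section{Fixed points}

\subsection{Proof of the main theorem}

\begin{lem}\label{support-lem}
Let $P\in\F[t_1,\ldots,t_r]$ be a homogeneous polynomial that vanishes in $H_G^*(X;\F)$. Then $P(a)=0$ for
every $(a,b)\in Z$.
\end{lem}

\begin{proof}
Specialize the model at $(a,b)$, and evaluate $P$ on the cocycles $t_i+a_iT\in M_K$. We get a cocycle
of charge $\ge0$, whose constant term is $P(a)$ times a power of $T$. By Proposition \ref{model-prop}(iii),
its image under $f$ represents the class $P=0$. Hence, it is a coboundary, and it remains to apply
Corollary \ref{unit-cor}.
\end{proof}

\begin{lem}\label{finite-lem}
The only point of $Z$ with $a=0$ is the origin.
\end{lem}

\begin{proof}
The idea is to repeat the above argument on the fiber $X$, where the classes $u$ are nilpotent.
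Specialize the model at a point $(0,b)\in Z$, and compose $f$ with the restriction $A_K\to C^*(X)_K$.
The cells of fiber degree zero have differentials and images defined over $\F$, and these images are cochains
on $G$. By Proposition \ref{model-prop}(v), all of these cells are killed by the composition. In particular, their
differentials have no constant terms, so they generate a differential ideal. Let $\overline M_K$ be the quotient.

The algebra $\overline M_K$ is free on the remaining cells, and can be identified with the part $\beta=0$ of $M_K$.
The map $\overline M_K\to C^*(X)_K$ is a quasi-isomorphism, since by Proposition \ref{model-prop}(i) it is
one on the associated graded complexes for the fiber degree. The cohomology of $d_0$ on $\overline M_K$ is the
free graded commutative algebra on the fiber generators. So Corollary \ref{unit-cor} holds for
$\overline M_K$, with the same proof.

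Assume that $b\ne0$, and let $u$ be a generator of smallest degree $n$ with $b_u\ne0$. By Proposition
\ref{model-prop}(v), the subcomplex $\overline M_{<n}$ of elements of fiber degree less than $n$ is defined over
$\F$, and so are its map to $C^*(X)$ and the cocycle $du\in\overline M_{<n}$. This subcomplex has no
cohomology in degree $n+1$. Hence, there is $z\in\overline M_{<n}$ of degree $n$, defined over $\F$, such
that $u+z$ is a cocycle. Removing components of negative charge as in the proof of Corollary \ref{unit-cor},
we may assume that $z$ has charge $\ge0$. It has no constant term, since $n>0$. The cocycle
$$w=u+z+b_uT^{n/2}$$
maps to a cocycle in $C^n(X)$, whose class is nilpotent. Thus, some power of $w$ is a coboundary. But this power has
charge $\ge0$ and a nonzero constant term, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-thm}]
The ideal of $Z$ is homogeneous, so by Lemma \ref{finite-lem} and the graded Nakayama lemma, the projection
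$Z\to\F^r$, $(a,b)\mapsto a$, is finite. By \eqref{Krull-eq}, its image has dimension at least $r-k$.

We finish by the standard localization argument (cf.\ \cite{Q}). Identify $\F[t_1,\ldots,t_r]$ with the ring of
functions on $G\ot\F$. Assume that all isotropy subgroups $E\subset G$ have ranks less than $r-k$. Then there is
a point $(a,b)\in Z$ such that $a$ lies in none of the subspaces $E\ot\F$. Choose a product of linear forms $P$
that vanishes on all of these subspaces but not at $a$. The class $P$ restricts to zero on every orbit, so by
induction on skeleta $P^{\dim X+1}=0$ in $H_G^*(X;\F)$. This contradicts Lemma \ref{support-lem}.
\end{proof}

\subsection{Examples}\label{ex-sec}

In the first two examples all actions are cellular and cohomologically trivial.

\begin{ex}
Let $L$ be a lens space $S^{2m-1}/(\Z/p)$, where $m\ge2$. Its cohomology is
$\Lambda(x)\ot\F_p[u]/(u^m)$, so all the powers $L^N$ have type $(3,m)$. Thus, for $p>1152\,m^3$ and for every
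$N$, the largest rank of an elementary abelian $p$-group acting freely on $L^N$ is equal to $N$. The
value $N$ is attained by letting $\Z/p^2$ act linearly on each sphere.
\end{ex}

\begin{ex}
Fix $m\ge2$, and let $X$ be a product of any number of complex Stiefel manifolds, unitary groups and partial flag
manifolds, all associated with vector spaces of dimension at most $m$. The standard presentations of their
cohomology show that $X$ has type $(2m,m)$. Thus, for $p>12m(4m)^{2m}$ the rank of a free action on $X$ is at
most the number of odd generators of $H^*(X)$. For example, the maximal rank for $U(m)^N$ is $mN$.
\end{ex}

\begin{ex}\label{sharp-ex}
The lower bound on $p$ in Theorem \ref{main-thm} has to grow with $e$. The Heisenberg representation
gives an action of $(\Z/p)^2$ on $\C P^{p-1}$ with cyclic isotropy groups. Adem and Smith \cite{AS} proved
that if a finite group acts on a finite simply connected complex $Y$, and all the isotropy groups have periodic
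cohomology, then it acts freely on a finite complex homotopy equivalent to $Y\times S^n$ for suitable large $n$.
For $Y=\C P^{p-1}$ we get a free, cohomologically trivial action with $r=2$ and $k\le1$, on a space of type $(4,p)$.
\end{ex}

\begin{rem}\label{nontriv-rem}
Let $X$ be homotopy equivalent to a product of $N$ spheres, of which $k$ are odd-dimensional, and let $p$ be as
in Corollary \ref{sphere-cor}. Consider an arbitrary free cellular action of $(\Z/p)^r$ on $X$, with $X$
finite-dimensional. An automorphism of $H^*(X;\Z)$ of finite order that is trivial on the indecomposables is
unipotent, and hence trivial. So the group acts on cohomology through an elementary abelian $p$-subgroup of
$GL_N(\Q)$, whose rank is at most $N/(p-1)$. Applying Corollary \ref{sphere-cor} to the kernel, we get
$$r\le k+\frac{N}{p-1}.$$
In particular, the rank conjecture holds for all actions on $X$ as soon as at least $N/(p-1)$ of the spheres are
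even-dimensional.
\end{rem}

\begin{thebibliography}{99}
\bibitem{AB} A.~Adem, W.~Browder, {\it The free rank of symmetry of $(S^n)^k$}, Invent. Math. 92 (1988), 431--440.
\bibitem{AS} A.~Adem, J.~H.~Smith, {\it Periodic complexes and group actions}, Ann. of Math. 154 (2001), 407--435.
\bibitem{AH} C.~Allday, S.~Halperin, {\it Lie group actions on spaces of finite rank}, Quart. J. Math. Oxford 29 (1978), 63--76.
\bibitem{BF} C.~Berger, B.~Fresse, {\it Combinatorial operad actions on cochains}, Math. Proc. Cambridge Philos. Soc. 137 (2004), 135--174.
\bibitem{BM} L.~Brantner, A.~Mathew, {\it Deformation theory and partition Lie algebras}, arXiv:1904.07352.
\bibitem{B} W.~Browder, {\it Cohomology and group actions}, Invent. Math. 71 (1983), 599--607.
\bibitem{C} G.~Carlsson, {\it On the rank of abelian groups acting freely on $(S^n)^k$}, Invent. Math. 69 (1982), 393--400.
\bibitem{F} B.~Fresse, {\it Koszul duality of operads and homology of partition posets}, Contemp. Math. 346 (2004), 115--215.
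\bibitem{HS} S.~Halperin, J.~Stasheff, {\it Obstructions to homotopy equivalences}, Adv. Math. 32 (1979), 233--279.
\bibitem{H} B.~Hanke, {\it The stable free rank of symmetry of products of spheres}, Invent. Math. 178 (2009), 265--298.
\bibitem{IW} S.~B.~Iyengar, M.~E.~Walker, {\it Examples of finite free complexes of small rank and small homology}, Acta Math. 221 (2018), 143--158.
\bibitem{M} M.~A.~Mandell, {\it $E_\infty$ algebras and $p$-adic homotopy theory}, Topology 40 (2001), 43--94.
\bibitem{OY} O.~B.~Okutan, E.~Yal\c{c}{\i}n, {\it Free actions on products of spheres at high dimensions}, arXiv:1207.2363.
\bibitem{Q} D.~Quillen, {\it The spectrum of an equivariant cohomology ring, I, II}, Ann. of Math. 94 (1971), 549--602.
\bibitem{S} A.~Seidenberg, {\it Differential ideals in rings of finitely generated type}, Amer. J. Math. 89 (1967), 22--42.
\bibitem{V} K.~VandeBogert, {\it Carlsson's conjecture and the generalized total rank conjecture in characteristic two}, arXiv:2607.22844.
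\end{thebibliography}
\end{document}
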